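\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{thme}{Theorem}
\newtheorem{coro}[thme]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\oInt}{\overline{Int}}
\DeclareMathOperator{\mo}{mod}
\DeclareMathOperator{\supp}{supp}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}\def\cI{\mathcal{I}}\def\cL{\mathcal{L}}
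\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}\def\cQ{\mathcal{Q}}\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}\def\cZ{\mathcal{Z}}
\def\tcM{\widetilde{\mathcal{M}}}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}
\def\la{\lambda}\def\om{\omega}\def\si{\sigma}\def\ze{\zeta}
\def\vep{\varepsilon}\def\vph{\varphi}
\def\tal{\widetilde{\alpha}}\def\bal{\overline{\alpha}}
\def\oti{\otimes}\def\rti{\rtimes}
\def\Meq{\cM_{\om,\al}}\def\Mequ{\cM_\al^\om}

\title[Rohlin actions of locally compact groups]
{Rohlin actions of locally compact groups on von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We will define the Rohlin property for actions of locally compact groups
on von Neumann algebras, and classify the actions having it up to strong
cocycle conjugacy. For an amenable group acting on an injective factor of
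any type, the property is characterized by a relative commutant condition.
It follows that every second countable amenable locally compact group has
a unique strictly outer action on the injective type II$_1$ factor up to
cocycle conjugacy, as conjectured by Houdayer and Marrakchi, and that the
conjecture of Masuda and Tomatsu on Rohlin flows holds for all injective
factors.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the classification of continuous actions of
locally compact groups on von Neumann algebras. We aim at showing that,
for an amenable group and an injective factor, a relative commutant
condition is enough to make an action classifiable. Groups are second
countable and algebras have separable preduals throughout.

Actions of discrete amenable groups on injective factors have long been
classified \cite{Co-outer,Ocn,KtST}. Continuous groups are harder, since
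pointwise outerness says little about the behavior of an action near the
neutral element. Masuda and Tomatsu \cite{MT} classified the flows on an
arbitrary von Neumann algebra which have the Rohlin property of Kishimoto
and Kawamuro \cite{Kishi,Kawamuro}. They conjectured
\cite[Conjecture 8.3]{MT} that a flow $\al$ on an injective factor $\cM$
has this property exactly when
\begin{equation}\label{eq:MT}
\tcM'\cap(\tcM\rti_{\tal}\R)=Z(\tcM),
\end{equation}
where $\tcM$ is the core. Shimada extended the classification to abelian
groups acting on factors \cite{Sh1}, and established the Rohlin property
of flows with faithful Connes--Takesaki module \cite{Sh2}. Nishihara
treated compact groups and amenable groups with a compact open subgroup
\cite{Ni1,Ni2}. Recently, Houdayer and Marrakchi \cite{HM} proved the
conjecture for the injective type II$_1$ factor $\cR$, by means of a
bicentralizer theory and a resonance argument particular to $\R$. They
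conjectured in turn \cite[Conjecture H]{HM} that, for every amenable
locally compact group, the strictly outer actions on $\cR$ have the Rohlin
property and form a single cocycle conjugacy class.

We will prove both conjectures. Our Rohlin property
(Definition \ref{defn:Rohlin}) makes sense for all locally compact groups,
and it is the usual one for $\R$. Thus the first result
(Theorem \ref{thm:class}) contains the main theorem of \cite{MT}.

\begin{thme}\label{thme:class}
Two Rohlin actions $\al,\be$ of a locally compact group $G$ on a von
Neumann algebra are strongly cocycle conjugate if and only if
$\al_g\be_g^{-1}$ is approximately inner for every $g\in G$.
\end{thme}

On a factor, the property is detected by the equicontinuous part $\Meq$ of
the central sequence algebra (Theorem \ref{thm:faithful}). For flows, this
was shown in \cite[\S7]{MT}.

\begin{thme}\label{thme:faithful}
An action $\al$ of an amenable locally compact group on a factor $\cM$ has
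the Rohlin property if and only if it is faithful on $\Meq$.
\end{thme}

Our main result (Theorem \ref{thm:inj}) removes central sequences from the
hypothesis. Let $\theta$ be the dual flow on $\tcM$, and put
$\bal_{(g,s)}:=\tal_g\circ\theta_s$.

\begin{thme}\label{thme:inj}
An action $\al$ of an amenable locally compact group $G$ on an injective
factor $\cM$ has the Rohlin property if and only if
\begin{equation}\label{eq:outer}
\tcM'\cap\bigl(\tcM\rti_{\bal}(G\times\R)\bigr)=Z(\tcM).
\end{equation}
For semifinite $\cM$, this is equivalent to
$\cM'\cap(\cM\rti_\al G)=\C$. For abelian $G$, it is equivalent to
$\tcM'\cap(\tcM\rti_{\tal}G)=Z(\tcM)$.
\end{thme}

In particular, (\ref{eq:MT}) characterizes Rohlin flows on injective
factors of all types. We also obtain the following results
(Corollaries \ref{cor:module} and \ref{cor:unique}).

\begin{coro}
Actions of an amenable locally compact group on an injective factor which
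satisfy $(\ref{eq:outer})$ are classified by the Connes--Takesaki module
up to strong cocycle conjugacy.
\end{coro}

\begin{coro}
A locally compact group is amenable if and only if it has exactly one
strictly outer action on $\cR$ up to cocycle conjugacy.
\end{coro}

The key step is Lemma \ref{lem:Gram}. As in Haagerup's work \cite{Ha}, we
begin by averaging over unitaries. We then take the square root of the
Gram matrix of these unitaries with respect to two almost invariant
vectors in $L^2(G)$. An inequality of Araki--Yamagami type \cite{AY} shows
that its entries are almost central and vary slowly under the action,
while strict outerness prevents them from being invariant. Random signs
turn the entries into a single bounded element. This last device is
borrowed from Marrakchi \cite[Theorem 2.1]{Ma}, who traces it back to
Haagerup; that theorem is also used in \cite{HM}. The proof of
Theorem \ref{thme:class} follows the intertwining scheme of \cite{EK,MT},
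but needs neither 2-cohomology vanishing nor disintegration.

Section 2 collects background material, and Section 3 introduces the
Rohlin property. Theorems \ref{thme:class}, \ref{thme:faithful} and
\ref{thme:inj} are proved in Sections 4, 5 and 6, respectively. Section 7
contains the applications, among them a proof of the uniqueness of the
injective type III$_1$ factor without bicentralizers. In Section 8, we
indicate what is left open.

\section{Preliminary}

\subsection{Notation}
A group $G$ carries a left Haar measure $|\cdot|$. Its neutral element is
$e$, and $\la$ denotes left translation of functions. The unitary group of
$\cM$ is $\cM^{\rm U}$, and $L^2(\cM)$ is the standard bimodule.
Automorphisms act canonically on $L^2(\cM)$, with
$\Ad w(\ze)=w\ze w^*$, and the Polish topology of $\Aut(\cM)$ is that of
pointwise convergence on $L^2(\cM)$. A bounded sequence $(x^\nu)$ is
\emph{central} if $\|[x^\nu,\vph]\|\to0$ for all $\vph\in\cM_*$, or
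equivalently, $\|x^\nu\ze-\ze x^\nu\|\to0$ for all $\ze\in L^2(\cM)$.

\subsection{Actions and crossed products}
Actions and cocycles are continuous. For an $\al$-cocycle $u$, we put
$\al^u_g:=\Ad u_g\circ\al_g$. Actions $\al,\be$ are \emph{strongly cocycle
conjugate} if $\be=\si\circ\al^u\circ\si^{-1}$ for some $u$ and some
$\si\in\oInt(\cM)$.

Define $\pi_\al\colon\cM\to\cM\oti L^\infty(G)$ by
$\pi_\al(x)(h):=\al_h(x)$. We realize $\cM\rti_\al G$ as the fixed point
algebra of $\al\oti\Ad\la$ on $\cM\oti B(L^2(G))$, in which $\cM$ sits
through $\pi_\al$. We call $\al$ \emph{strictly outer} if
$\cM'\cap(\cM\rti_\al G)=Z(\cM)$. Set
\[
\cD(\al):=\pi_\al(\cM)'\cap\bigl(\cM\oti B(L^2(G))\bigr).
\]

\begin{lem}\label{lem:D}
\begin{enumerate}
\item $\al$ is strictly outer if and only if $\cD(\al)$ commutes with
$L^\infty(G)$.
\item Let $G=G_1\times G_2$. If $\al$ is strictly outer, so is
$\al|_{G_1}$. The converse holds when $\cD(\al)$ commutes with
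$L^\infty(G_2)$.
\end{enumerate}
\end{lem}
\begin{proof}
A von Neumann algebra with a $G$-action which contains a unital
equivariant copy of $L^\infty(G)$ is generated by this copy and the fixed
point algebra \cite[Chapter II, \S2]{NT}. Applied to $\al\oti\Ad\la$ on
$\cD(\al)$, this shows that $\cD(\al)$ is generated by $L^\infty(G)$ and
$\cM'\cap(\cM\rti_\al G)$. On the other hand, the elements of
$\cM\rti_\al G$ commuting with $L^\infty(G)$ are precisely those of
$\pi_\al(\cM)$. These two facts give (1). For (2), apply the second one to
$\cM\rti G=(\cM\rti G_1)\rti G_2$.
\end{proof}

\subsection{Core and canonical extension}
The core $\tcM$ has a faithful normal semifinite trace $\tau$ with
$\tau\circ\theta_s=e^{-s}\tau$. It contains a $\theta$-equivariant copy of
$L^\infty(\R)$, and $\tcM^\theta=\cM$. The canonical extension $\tal_g$
preserves $\tau$ and commutes with $\theta$. Its restriction to $Z(\tcM)$
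is the module $\mo(\al_g)$. Central sequences of $\cM$ stay central in
$\tcM$ \cite[\S4.2]{MT}. For an injective factor,
$\oInt(\cM)=\ker(\mo)$ \cite[Theorem 1]{KST}.

\subsection{Ultraproduct von Neumann algebras}
Fix a free ultrafilter $\om$ on $\N$. Let $\cM^\om\supset\cM_\om$ be the
ultraproduct and the central sequence algebra \cite[Chapter 5]{Ocn}. The
weak limit $\tau^\om\colon\cM^\om\to\cM$ maps $\cM_\om$ to $Z(\cM)$, and
we put $\vph^\om:=\vph\circ\tau^\om$. For a factor, $\tau^\om$ restricts
to a tracial state $\tau_\om$ on $\cM_\om$.

A sequence $(x^\nu)$ is \emph{equicontinuous} for $\al$ if for every
strong$*$ neighborhood $O$ of $0$, there are a neighborhood $U$ of $e$ and
$W\in\om$ with $\al_g(x^\nu)-x^\nu\in O$ for $g\in U$, $\nu\in W$. Such
sequences define von Neumann algebras $\Mequ\supset\cM$ and
$\Meq:=\Mequ\cap\cM_\om$, on which $\al$ acts continuously. The system
$(\Meq,\al)$ does not change under cocycle perturbation. For products of
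translates $\al_g(x^\nu)$ of elements of $\Mequ$, the limits along $\om$
of matrix coefficients and of the norms below are uniform when the
parameters range over compact sets. See \cite[\S3]{MT} and
\cite[\S1.3]{Ni2} for these facts.

For $y=(y^\nu)\in\cM^\om$ and $\ze,\ze'\in L^2(\cM)$, we write
$\|y\ze-\ze'y\|:=\lim_{\om}\|y^\nu\ze-\ze'y^\nu\|$. For
$\eta\in L^2(\cM)$, let $\mu_\eta:=\langle\tau^\om(\cdot)\eta,\eta\rangle$
on $\cM_\om$. If $(q_k)$ is a finite partition of unity in $\cM_\om$ and
$y=\sum_ky_kq_k$ with $y_k\in\cM$, then centrality gives
\begin{equation}\label{eq:norm}
\|y\ze-\ze'y\|^2=\sum_k\mu_{y_k\ze-\ze'y_k}(q_k).
\end{equation}
Since $\tau^\om$ is center valued on $\cM_\om$, we also have
\begin{equation}\label{eq:mu}
\mu_{a\ze-\ze'a}\leq2\|a\|^2(\mu_\ze+\mu_{\ze'})
\quad\mbox{for }a\in\cM.
\end{equation}

\section{Rohlin actions}

A globally invariant abelian von Neumann subalgebra $\cA\subset\Meq$ with
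separable predual has a point realization $\cA=L^\infty(X)$, where $X$ is
a nonsingular standard $G$-space and $\al_g(f)(x)=f(g^{-1}x)$.

\begin{defn}\label{defn:Rohlin}
A \emph{tower} for $\al$ consists of such a unital subalgebra
$\cA=L^\infty(X)$ and a Borel map $t\colon X\to G$. Its \emph{defect} at
$g\in G$ is the projection $d_g\in\cA$ of the set
\[
\{x\in X\mid t(g^{-1}x)\neq g^{-1}t(x)\}.
\]
We will say that $\al$ has the \emph{Rohlin property} if for every compact
$K\subset G$, $\vep>0$ and normal state $\vph$ on $\cM$, there is a tower
with $\vph^\om(d_g)<\vep$ for all $g\in K$.
\end{defn}

This property is clearly stable under cocycle perturbation.

\begin{prop}
A flow $\al$ has the Rohlin property if and only if for each $p\in\R$,
there is a unitary $v\in\Meq$ with $\al_s(v)=e^{ips}v$ for all $s$.
\end{prop}
\begin{proof}
Suppose that $v$ is such a unitary for $p=-2\pi/S$, and let $0<2T<S$. Then
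$W^*(v)=L^\infty(\R/S\Z,\mu)$ for a quasi-invariant $\mu$, and $\al$ acts
by rotation. Some arc $[c-T,c+T]$ has $\vph^\om$-measure at most $2T/S$.
Let $t(x)$ be the representative of $x$ in $[c,c+S)$. The defects $d_s$,
$|s|\leq T$, are supported in this arc, and $S$ can be arbitrarily large.

Conversely, for any tower, $v:=e^{-ipt}\in\cA$ satisfies
$\al_s(v)=e^{ips}v$ off $d_s$. Take better and better towers, and pick one
term from a unitary representing sequence of each $v$. We obtain a central
sequence with $\al_s(v^\nu)-e^{ips}v^\nu\to0$ strongly$*$, uniformly on
compact sets. It is equicontinuous and defines the desired unitary.
\end{proof}

\section{Classification of Rohlin actions}

In this section, $G$ and $\cM$ are arbitrary. We normalize the Haar
measure so that $|V|=1$ for some compact set $V$. Convergence of actions
and of cocycles is meant uniformly on compact subsets of $G$.

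\subsection{Averaging along a tower}
We will evaluate unitary valued functions at $t(x)r$ rather than at
$t(x)$, and integrate over $r\in V$. This makes the estimates independent
of the position of the tower relative to $Z(\cM)$.

\begin{lem}\label{lem:average}
Let $\al$ be a Rohlin action, $K\subset G$ and $\Psi\subset L^2(\cM)$
compact sets, and $\vep>0$. There is a compact $L\subset G$ such that
every Borel map $v\colon G\to\cM^{\rm U}$ with finite range yields
unitaries $w_r\in\Mequ$, $r\in V$, with the following property. Let
$g\in K$ and $\ze,\ze'\in\Psi$, and put $N(y):=\|y\ze-\ze'y\|^2$. Let
$P(a,b)$ be a $*$-polynomial with coefficients in $\cM$, of norm at most
$2$ on pairs of unitaries of $\cM$. Then
\[
\int_VN\bigl(P(w_r,\al_g(w_r))\bigr)\,dr
\leq\vep+\int_LN\bigl(P(v_h,\al_g(v_{g^{-1}h}))\bigr)\,dh.
\]
\end{lem}
\begin{proof}
Using a faithful state and the compactness of $\Psi$, take a tower and a
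compact $L_0\subset G$ such that $d'_g:=d_g\vee1_{\{t\notin L_0\}}$
satisfies $\mu_\ze(d'_g)<\vep/16$ for $g\in K$ and $\ze\in\Psi$. Put
$L:=L_0V$.

Write $v=\sum_iv_i1_{B_i}$ for a finite Borel partition $(B_i)$ of $G$.
Let $q_i^r\in\cA$ be the projection of $\{x\mid t(x)r\in B_i\}$, and set
$w_r:=\sum_iv_iq_i^r$. The projections $q_{ij}^r:=q_i^r\al_g(q_j^r)$ form
a partition of unity commuting with $\cM$. Hence
$P(w_r,\al_g(w_r))=\sum_{i,j}P_{ij}q_{ij}^r$, where
$P_{ij}:=P(v_i,\al_g(v_j))$. By (\ref{eq:norm}), the integrand on the left
is $\sum_{i,j}\mu_{\eta_{ij}}(q_{ij}^r)$, where
$\eta_{ij}:=P_{ij}\ze-\ze'P_{ij}$.

By (\ref{eq:mu}), the part of this sum under $d'_g$ is at most
$8(\mu_\ze+\mu_{\ze'})(d'_g)<\vep$. The projection $(1-d'_g)q_{ij}^r$ is
supported in $\{x\mid t(x)r\in B_i\cap gB_j\cap L\}$. By Fubini's theorem
and the left invariance of the Haar measure,
\[
\int_V\mu_{\eta_{ij}}\bigl((1-d'_g)q_{ij}^r\bigr)\,dr
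\leq|B_i\cap gB_j\cap L|\,\|\eta_{ij}\|^2.
\]
The sum of the right hand sides is the integral over $L$ in the statement.
\end{proof}

The next lemma converts integrated estimates into uniform ones.

\begin{lem}\label{lem:uniform}
Let $\rho^n,\rho$ be continuous unitary representations of $G$ on one
Hilbert space. If $\int_K\|\rho^n_g\ze-\rho_g\ze\|^2dg\to0$ for all $\ze$
and compact $K$, then $\rho^n_g\ze\to\rho_g\ze$ uniformly on compact sets.
\end{lem}
\begin{proof}
The vectors $\rho(f)\ze$, $f\in C_c(G)$, are total, and
\[
\|(\rho^n_g-\rho_g)\rho(f)\ze\|
\leq\|(\rho(f)-\rho^n(f))\ze\|+\|(\rho^n(\la_gf)-\rho(\la_gf))\ze\|.
\]
The right hand side tends to $0$ uniformly for $g$ in a compact set.
\end{proof}

\subsection{Approximation by cocycle perturbation}

\begin{prop}\label{prop:dense}
Let $\al$ be a Rohlin action and $\be$ an action with
$\be_g\al_g^{-1}\in\oInt(\cM)$ for all $g$. Then there are
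$w_n\in\cM^{\rm U}$ such that $\Ad w_n\circ\al\circ\Ad w_n^*\to\be$. In
particular, $\be$ is a limit of cocycle perturbations of $\al$.
\end{prop}
\begin{proof}
Fix a compact $K$, a finite $\Phi\subset L^2(\cM)$ and $\vep>0$. We apply
Lemma \ref{lem:average} with $\Psi=\al_K(\Phi)\cup\be_K(\Phi)$,
$P(a,b)=ab^*$ and $(\ze,\ze')=(\al_g(\eta),\be_g(\eta))$, $\eta\in\Phi$.
Take Borel maps $v^m$ with finite range such that
$\Ad v^m_h\to\be_h\al_h^{-1}$ for every $h$. Then for all $g,h$,
\[
\Ad\bigl(v^m_h\al_g(v^m_{g^{-1}h})^*\bigr)\circ\al_g
\longrightarrow
\be_h\al_h^{-1}\al_g\al_{g^{-1}h}\be_{g^{-1}h}^{-1}=\be_g.
\]
Integrate the inequality of the lemma over $g\in K$ and sum over
$\eta\in\Phi$. By dominated convergence, for large $m$ and some $r$, the
unitary $w=w_r$ satisfies
\[
\sum_{\eta\in\Phi}\int_K
\|\Ad(w\al_g(w^*))(\al_g(\eta))-\be_g(\eta)\|^2\,dg
<(|K|+1)\,\#\Phi\,\vep.
\]
By equicontinuity, the same holds for some term of a unitary representing
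sequence of $w$. As $K,\Phi,\vep$ are arbitrary, Lemma \ref{lem:uniform}
completes the proof.
\end{proof}

\subsection{Approximate vanishing of 1-cohomology}

\begin{prop}\label{prop:local}
Let $\al$ be a Rohlin action and $u^n$ be $\al$-cocycles with
$\al^{u^n}\to\al$. Then there are $w_n\in\cM^{\rm U}$ such that
$\Ad w_n\to\id$ and the $\al$-cocycles $c^n_g:=w_n^*u^n_g\al_g(w_n)$
converge to $1$.
\end{prop}
\begin{proof}
Fix a compact $K\ni e$, a finite $\Phi\subset L^2(\cM)$ and $\vep>0$. Let
$L$ be given by Lemma \ref{lem:average} for $\Psi=\Phi\cup\{0\}$. For all
large $n$, the cocycle $u:=u^n$ satisfies
$\int_L\|[u_h,\ze]\|^2dh<\vep$ for $\ze\in\Phi$. Take Borel maps $v^m$
with finite range converging pointwise to $u$. Then
\[
(v^m_h)^*u_g\al_g(v^m_{g^{-1}h})\longrightarrow
u_h^*u_g\al_g(u_{g^{-1}h})=1.
\]
We use the lemma once with $P=a$, $\ze'=\ze$, and once with
$P=a^*u_gb-1$, $\ze'=0$. As in the previous proof, we get
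$w\in\cM^{\rm U}$ such that
\[
\sum_{\ze\in\Phi}\Bigl(\|[w,\ze]\|^2
+\int_K\|(w^*u_g\al_g(w)-1)\ze\|^2\,dg\Bigr)<(|K|+3)\,\#\Phi\,\vep.
\]
A diagonal argument gives $w_n$ with $\Ad w_n\to\id$ and
$\int_K\|(c^n_g-1)\ze\|^2dg\to0$ for all $K$ and $\ze$. Now apply
Lemma \ref{lem:uniform} to $\rho^n_g\ze:=c^n_g\al_g(\ze)$ and
$\rho_g\ze:=\al_g(\ze)$, noting that the sets $\al_K(\ze)$ are compact.
\end{proof}

\subsection{Proof of the classification theorem}

\begin{thm}\label{thm:class}
Rohlin actions $\al,\be$ of $G$ on $\cM$ are strongly cocycle conjugate if
and only if $\al_g\be_g^{-1}\in\oInt(\cM)$ for all $g\in G$.
\end{thm}
\begin{proof}
Necessity holds because $\oInt(\cM)$ is normal in $\Aut(\cM)$. For
sufficiency, consider the Polish group
$\cG:=C(G,\cM^{\rm U})\rti\oInt(\cM)$, with product
$(c',\si')(c,\si)=(c'\si'(c),\si'\si)$ and a complete metric $d$. It acts
continuously on the metrizable space $C(G,\Aut(\cM))$ by
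\[
\bigl((c,\si)\cdot\ga\bigr)_g:=\Ad c_g\circ\si\circ\ga_g\circ\si^{-1}.
\]
Call $(c,\si)$ \emph{admissible} for an action $\ga$ if $c$ is a cocycle
for $\si\ga\si^{-1}$. This is a closed condition, and it is preserved by
composition and inversion in the obvious sense. For a $\ga$-cocycle $u$
and a unitary $w$, the element $k:=(1,\Ad w)(w^*u\ga(w),\id)$ is
admissible for $\ga$, and $k\cdot\ga=\ga^u$. Thus
Proposition \ref{prop:local} implies:
\begin{itemize}
\item[$(*)$] For a Rohlin action $\ga$ and a neighborhood $\cV$ of $1$ in
$\cG$, there is an open set $\cO\ni\ga$ such that every cocycle
perturbation of $\ga$ in $\cO$ equals $k\cdot\ga$ for an admissible
$k\in\cV$.
\end{itemize}

Put $\ga^{-1}:=\be$, $\ga^0:=\al$ and $k_0:=1$. We construct $\ga^n$ and
admissible $k_n$ such that $\ga^n=k_n\cdot\al$ for even $n\geq0$ and
$\ga^n=k_n\cdot\be$ for odd $n\geq1$. Given $\ga^n$ and $k_n$, choose
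$\cV_n$ with $d(kk_n,k_n)<2^{-n}$ for $k\in\cV_n$. Take $\cO_n\ni\ga^n$ as
in $(*)$, of diameter less than $2^{-n}$, and contained in $\cO_{n-1}$ if
$n\geq1$. By Proposition \ref{prop:dense}, some cocycle perturbation
$\ga^{n+1}$ of $\ga^{n-1}$ lies in $\cO_n$. If $n=0$, this cocycle defines
$k_1$. If $n\geq1$, then $\ga^{n+1}\in\cO_{n-1}$, so that
$\ga^{n+1}=k\cdot\ga^{n-1}$ with an admissible $k\in\cV_{n-1}$, and we set
$k_{n+1}:=kk_{n-1}$.

The limits $k:=\lim k_{2n}$ and $k':=\lim k_{2n+1}$ exist and are
admissible for $\al$ and $\be$, respectively. Since the diameters of
$\cO_n$ tend to $0$, we have $k\cdot\al=k'\cdot\be$. Hence $k'^{-1}k$ is a
strong cocycle conjugacy.
\end{proof}

\section{A characterization of Rohlin property}

Let $\al$ be an action of $G$ on a factor $\cM$. By a \emph{system}, we
mean a trace preserving action $\be$ of $G$ on a tracial von Neumann
algebra $(\cB,\tau)$. We say that it \emph{occurs} if it has an
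equivariant trace preserving embedding into $\Meq$. The \emph{moments} of
a sequence $(b_j)$ of contractions in $\cB$ are the functions
\[
(g_1,\dots,g_d)\mapsto
\tau\bigl(\be_{g_1}(b_{j_1})^{\epsilon_1}\cdots
\be_{g_d}(b_{j_d})^{\epsilon_d}\bigr),\quad\epsilon_i\in\{1,*\}.
\]
The sequence is \emph{generating} if its translates generate $\cB$. The
next lemma is a form of Ocneanu's reindexation tricks
\cite[Chapter 5]{Ocn}.

\begin{lem}\label{lem:occur}
\begin{enumerate}
\item Suppose that the moments of a generating sequence of $\cB$ are
locally uniform limits of moments of sequences in systems which occur.
Then $\cB$ occurs.
\item Finite and countable tensor products of systems which occur also
occur.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a faithful normal state $\vph$ on $\cM$ and a generating sequence
$(b_j)$. We claim that $\cB$ occurs if and only if there are central
sequences $(x_j^\nu)_\nu$ of contractions in $\cM$ whose moments with
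respect to $\al$ and $\vph$ converge locally uniformly to those of
$(b_j)$. For necessity, pass to a subsequence of representing sequences.
Conversely, the convergence of the second moments shows that each
$(x_j^\nu)_\nu$ is equicontinuous and so defines $x_j\in\Meq$. Then
$\be_g(b_j)\mapsto\al_g(x_j)$ preserves traces of monomials, and extends
to an embedding.

Now (1) follows by a diagonal argument. For (2), let $(x_j^\nu)$ and
$(y_j^\nu)$ correspond to two systems. Fix $\nu$ and let $k\to\infty$.
Monomials in the $\al_g(y_j^k)$ are central, uniformly for $g$ in compact
sets. Since $\cM$ is a factor, they are weakly close to scalars. Hence
each mixed moment of $(x_j^\nu)$ and $(y_j^k)$ asymptotically splits into
the product of its two parts, locally uniformly. So $(x_j^\nu)$ and
$(y_j^{k(\nu)})$ realize the tensor product if $k(\nu)$ grows fast enough.
Countable products are covered by (1).
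\end{proof}

The following is a standard consequence of the Connes--Feldman--Weiss
theorem.

\begin{lem}\label{lem:CFW}
Let an amenable group $G$ act freely on a standard probability space
$(X,\mu)$, preserving $\mu$. Then there are Borel maps $t_n\colon X\to G$
such that
$\ell_n(g):=\mu\{x\mid t_n(g^{-1}x)\neq g^{-1}t_n(x)\}$ tends to $0$
uniformly on compact sets.
\end{lem}
\begin{proof}
By \cite{Ke}, there are a Borel set $Y\subset X$ meeting every orbit in a
countable set and a Borel map $p\colon X\to Y$ with $p(x)\in Gx$. Let $E$
be the orbit equivalence relation restricted to $Y$. Take probability
densities $f_n$ on $G$ with $\|\la_gf_n-f_n\|_1\to0$ for all $g$, and let
$m_n^y$ be the image of $f_n(h)\,dh$ under $h\mapsto p(h^{-1}y)$. Then
$\|m_n^{gy}-m_n^y\|_1\leq\|\la_gf_n-f_n\|_1$, so $E$ is amenable. By
\cite{CFW}, outside an $E$-invariant $p_*\mu$-null set, $E$ is an
increasing union of Borel equivalence relations $E_n$ with finite classes.

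Let $s_n(x)$ be the least element of the $E_n$-class of $p(x)$ in a fixed
Borel linear order, and define $t_n$ by $x=t_n(x)s_n(x)$. Then
$\ell_n(g)=\mu\{x\mid s_n(g^{-1}x)\neq s_n(x)\}$ tends to $0$ for each
$g$. Moreover, $\ell_n(g)\leq\ell_n(gh)+\ell_n(h)$. Integrating over
$h\in V$, we get
$\sup_K\ell_n\leq\int_{KV}\ell_n+\int_V\ell_n\to0$.
\end{proof}

Recall that the Gaussian system of an orthogonal representation is an
abelian algebra generated by unitaries $W(x)$ with $W(x)W(y)=W(x+y)$ and
$\tau(W(x))=e^{-\|x\|^2/2}$. We will produce one by the algebraic central
limit theorem (cf.\ \cite{GW}).

\begin{thm}\label{thm:faithful}
For an action $\al$ of an amenable group $G$ on a factor $\cM$, the
following are equivalent:
\begin{enumerate}
\item $\al$ has the Rohlin property;
\item $\al$ is faithful on $\Meq$;
\item some free probability measure preserving action of $G$ occurs.
\end{enumerate}
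\end{thm}
\begin{proof}
(1)$\Rightarrow$(2). If $g\neq e$ acts trivially on $\Meq$, then every
tower satisfies $t(g^{-1}x)=t(x)$ almost everywhere, so $d_g=1$.

(2)$\Rightarrow$(3). Since $G\setminus\{e\}$ is Lindel\"of, there are
countably many self-adjoint $x_j\in\Meq$ of trace zero such that each
$g\neq e$ moves one of them. Their translates generate a system $\cB$. By
Lemma \ref{lem:occur}, $\cB^{\oti n}$ occurs. Put
$b_j^{(n)}:=\exp(ix_j/\sqrt n)^{\oti n}$. For
$z_k=\pm\al_{g_k}(x_{j_k})$, the trace property gives
\[
\tau_\om\bigl(e^{iz_1/\sqrt n}\cdots e^{iz_d/\sqrt n}\bigr)
=1-\frac{\|z_1+\cdots+z_d\|_2^2}{2n}+O(n^{-3/2}),
\]
uniformly in the $g_k$. Taking $n$-th powers, we see that the moments of
$(b_j^{(n)})_j$ converge uniformly to those of $(W(x_j))_j$ in the
Gaussian system of $L^2(\cB)_{\rm sa}$. So the abelian system $\cA_0$
generated by the translates of the $W(x_j)$ occurs, and $G$ acts
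faithfully on it.

Realize $\cA_0$ by a continuous action on a compact metric space $X_0$
with an invariant measure of full support. Almost every point of $X_0^\N$
is a dense sequence in $X_0$, and so has trivial stabilizer. The system
$L^\infty(X_0^\N)$ occurs by Lemma \ref{lem:occur}.

(3)$\Rightarrow$(1). Use Lemma \ref{lem:CFW} and the equality
$\vph^\om=\tau_\om$ on $\cM_\om$.
\end{proof}

\section{Actions on injective factors}

\subsection{Relative commutants}
We first extend the Connes--Takesaki relative commutant theorem
\cite[Theorem II.5.1]{CT}. The argument is modeled on theirs. A trace
preserving counterpart is the resonance theorem \cite[Theorem D]{HM}.

\begin{prop}\label{prop:CT}
Let $\ga$ be an action of an abelian group $H$ on a von Neumann algebra
$\cQ$. Let $\tau$ be a faithful normal semifinite trace with
$\tau\circ\ga_h=\chi(h)\tau$, where $\chi\colon H\to\R_+^*$ is a
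continuous homomorphism. Then $\cD(\ga)$ commutes with all bounded Borel
functions of $\chi$.
\end{prop}
\begin{proof}
We write $H$ additively. Let $x\in\cD(\ga)$, and let $K_1,K_2$ be compact
sets with $\chi(h-k)\leq\rho<1$ for $h\in K_1$, $k\in K_2$. Since
$\cD(\ga)$ is self-adjoint, it suffices to show $1_{K_1}x1_{K_2}=0$. Fix
$z\in\cQ\cap L^1(\cQ,\tau)$, and put
\[
s(r):=1_{K_1}\,\bigl(\tau(\ga_r(z)\,\cdot\,)\oti\id\bigr)(x)\,1_{K_2}
\in B(L^2(H)).
\]
This is norm continuous in $r\in H$, and
$\|s(r)\|\leq\chi(r)\|z\|_1\|x\|$.

Let $A$ be the set of $\phi\in C_c(H)$ with $\hat\phi\in L^1(\hat H)$. For
$\phi\in A$ and $p,q\in\Z$, Fourier inversion shows that
$(h,k)\mapsto\phi(r-ph-qk)$ is a Schur multiplier of norm at most
$\|\hat\phi\|_1$. Here $h$ is the row variable and $k$ the column
variable. Denoting its action by $\circ$, we set
\[
I_{p,q}(\phi):=\int_H\phi(r-ph-qk)\circ s(r)\,dr.
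\]
The integrand vanishes unless $r\in\supp\phi+pK_1+qK_2$.

For $z':=\int\phi(r)\ga_r(z)\,dr$, we have
$\pi_\ga(z')(h)=\int\phi(r-h)\ga_r(z)\,dr$. Compress the equality
$\pi_\ga(z')x=x\pi_\ga(z')$ by $1_{K_1}$ and $1_{K_2}$, take a matrix
coefficient in $L^2(H)$, and apply $\tau$. This gives
$I_{1,0}(\phi)=I_{0,1}(\phi)$ for all $\phi\in A$.

Now let $\phi=\phi_1*\phi_2$ with $\phi_1,\phi_2\in A$. Apply the
multiplier $\phi_2(r'-ph-qk)$ to the last equality for
$\phi_1(\cdot-r')$, and integrate over $r'$. We obtain
$I_{p+1,q}(\phi)=I_{p,q+1}(\phi)$, and hence
$I_{0,0}(\phi)=I_{n,-n}(\phi)$ for all $n\in\N$. On
$C_n:=\supp\phi+n(K_1-K_2)$, we have $\chi=O(\rho^n)$. Moreover, $|C_n|$
grows at most polynomially because $H$ is abelian. Therefore
$I_{n,-n}(\phi)\to0$, and $\int\phi(r)s(r)\,dr=0$. Letting $\phi$ run
through an approximate unit, we get $s(0)=0$. Since $z$ is arbitrary,
$1_{K_1}x1_{K_2}=0$.
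\end{proof}

By Lemma \ref{lem:D}, we recover the fact that trace scaling flows, and
$\theta$ in particular, are strictly outer.

\begin{prop}\label{prop:necessary}
Let $\al$ be an action of any group $G$ on a factor $\cM$. If $\al$ is
faithful on $\Meq$, then $\al$ and $\bal$ are strictly outer.
\end{prop}
\begin{proof}
Let $\ga$ be $\al$ or $\bal$, and $x\in\cD(\ga)$. For $b,c\in\Meq$, the
operators $(c^\nu\oti1)\pi_\ga(b^\nu)$ converge weakly along $\om$ to the
scalar function $f(g):=\tau_\om(c\,\al_g(b))$. The element $x$ commutes
with $\pi_\ga(b^\nu)$, and $[c^\nu\oti1,x]\to0$ strongly$*$ by centrality.
Hence $x$ commutes with $f$. These functions separate the points of $G$,
so they generate $L^\infty(G)$. Now use Lemma \ref{lem:D} and the strict
outerness of $\theta$.
\end{proof}

\subsection{Square root of a Gram matrix}
Let $\cL$ be a Hilbert space with a fixed orthonormal basis. For
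$a,b\in\cQ\oti B(\cL)$ and $\ze\in L^2(\cQ)$, we write
\[
\|a\ze-\ze b\|^2:=\sum_{p,q}\|a_{pq}\ze-\ze b_{pq}\|^2.
\]

\begin{lem}\label{lem:Lip}
Suppose that $a,b$ are self-adjoint and $\|a\ze\|,\|\ze b\|<\infty$. Then
$\|f(a)\ze-\ze f(b)\|\leq\|a\ze-\ze b\|$ for every $1$-Lipschitz function
$f\colon\R\to\R$.
\end{lem}
\begin{proof}
On the standard Hilbert space of $\cQ\oti B(\cL)$, left multiplication by
$a$ and right multiplication by $b$ are commuting self-adjoint operators.
By their joint spectral decomposition, the inequality holds for the vector
$\ze\oti p$, where $p$ is a diagonal projection of finite rank. Let
$p\to1$, and use Fatou's lemma on the left hand side.
\end{proof}

In the rest of this subsection and in the next, we assume that
\begin{equation}\label{eq:Q}
\cQ=\cR_0\oti\cI\oti\cZ,
\end{equation}
where $\cR_0$ is $\C$ or $\cR=\bigotimes_\N M_2(\C)$, $\cI$ is a type I
factor, and $\cZ$ is abelian. By \cite{Co-inj} and disintegration,
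semifinite injective factors and the cores of injective factors have this
form.

\begin{lem}\label{lem:Gram}
Let $\ga$ be a strictly outer action of a group $H$ on $\cQ$. Let
$\xi_0,\xi_1\in L^2(H)$ be unit vectors with $|\xi_0|=|\xi_1|$, and put
$\Delta_i(h):=\|\la_h\xi_i-\xi_i\|$. Let $\Phi\subset L^2(\cQ)$ be finite,
$\ze_0\in L^2(\cQ)$ a unit vector, and $\de>0$. Then there are finitely
many self-adjoint $y_j\in\cQ$ with $\sum_jy_j^2=2$ such that for all
$h\in H$ and $\ze\in\Phi$,
\begin{align}
\Bigl(\sum_j\|\ga_h(y_j)\ze-\ze y_j\|^2\Bigr)^{1/2}
&\leq\sqrt2\,\bigl(\Delta_0(h)+\Delta_1(h)\bigr)\|\ze\|+\de,
\label{eq:upper}\\
\Bigl(\sum_j\|(\ga_h(y_j)-y_j)\ze_0\|^2\Bigr)^{1/2}
&\geq\tfrac12\bigl(\Delta_1(h)-\Delta_0(h)\bigr)-\de.
\label{eq:lower}
\end{align}
\end{lem}
\begin{proof}
We put $\pi:=\pi_\ga$ and $\cP:=\cQ\oti B(L^2(H))$.

\smallskip\noindent{\bf Step 1.} \emph{Choice of almost central unitaries.}

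Let $\cN_k\subset\cQ$ be generated by $\cZ$ and by the tensor factors of
$\cR_0$ beyond the $k$-th. Then $\cQ=\cN_k\oti\cI_k$ for a type I factor
$\cI_k$. The seminorms
$\kappa_k(\ze):=\sup_{u\in\cN_k^{\rm U}}\|[u,\ze]\|\leq2\|\ze\|$ decrease
to $0$, since the vectors commuting with some $\cN_k$ are dense. So we can
fix $k$ such that
\begin{equation}\label{eq:kappa}
4\int_H|\xi_0(g)|^2\kappa_k(\ga_g^{-1}(\ze))^2\,dg\leq\de^2
\quad\mbox{for }\ze\in\Phi.
\end{equation}
As $\pi(\cI_k)$ is a type I subfactor of $\pi(\cN_k)'\cap\cP$,
Lemma \ref{lem:D} gives
\[
\pi(\cN_k)'\cap\cP=\pi(\cI_k)\vee\cD(\ga)\subset\cQ\oti L^\infty(H).
\]
Let $\psi\in\cP_*$ be the difference of the vector states of
$\ze_0\oti\xi_0$ and $\ze_0\oti\xi_1$. It vanishes on
$\cQ\oti L^\infty(H)$ because $|\xi_0|=|\xi_1|$.

Take increasing finite subgroups $\Omega_l\subset\cN_k^{\rm U}$ which
together generate $\cN_k$. Let $E_l\colon\cP\to\pi(\Omega_l)'\cap\cP$ be
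the average of $\Ad\pi(u)$ over $u\in\Omega_l$. If
$a_l\in\pi(\Omega_l)'\cap\cP$ are contractions, then every weak cluster
point of $(a_l)$ lies in $\pi(\cN_k)'\cap\cP$, so $\psi(a_l)\to0$. Hence
$\|\psi\circ E_l\|\to0$. Fix $l$ with $\|\psi\circ E_l\|\leq\de^2$, and
put $\Omega:=\Omega_l$ and $n:=\#\Omega$. Define an isometry
\[
J\colon L^2(H)\to\bigl(L^2(\cQ)\oti L^2(H)\bigr)^\Omega,\quad
J\xi:=n^{-1/2}\bigl(\pi(u)(\ze_0\oti\xi)\bigr)_{u\in\Omega}.
\]
Letting $\cP$ act diagonally, we have
$\|aJ\xi_0\|^2-\|aJ\xi_1\|^2=\psi(E_l(a^*a))$. Therefore
\begin{equation}\label{eq:J}
\|aJ\xi_1\|\leq\|aJ\xi_0\|+\de\|a\|\quad\mbox{for all }a\in\cP.
\end{equation}

\smallskip\noindent{\bf Step 2.} \emph{Definition of the $y_j$.}

Let $\cL_0:=\ell^2(\Omega\times\{0,1\})$, with basis $(\epsilon_{u,i})$.
For $h\in H$, define $X_h\in\cQ\oti B(\cL_0,L^2(H))$ by
\[
X_h(\ze\oti\epsilon_{u,i}):=n^{-1/2}\pi(u)(\ze\oti\la_h\xi_i).
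\]
The Gram matrix $X_h^*X_h\in\cQ\oti B(\cL_0)$ has the entries
\[
\frac1n\int_H\overline{\xi_i(h^{-1}g)}\,\xi_{i'}(h^{-1}g)\,
\ga_g(u^*u')\,dg.
\]
Put $y:=|X_e|$. This formula shows that
\[
(\ga_h\oti\id)(y)=|X_h|,\qquad(\id\oti\Tr)(y^2)=2.
\]
Expand $y=\sum_jy_j\oti m_j$, where the $m_j$ are self-adjoint matrices
forming an orthonormal basis for the Hilbert--Schmidt norm. Then
$y_j=y_j^*$ and $\sum_jy_j^2=2$. The left hand sides of (\ref{eq:upper})
and (\ref{eq:lower}) are $\|\,|X_h|\ze-\ze|X_e|\,\|$ and
$D:=\|(|X_h|-|X_e|)\ze_0\|$, respectively.

\smallskip\noindent{\bf Step 3.} \emph{The upper estimate.}

By Parseval's identity in $L^2(H)$,
\[
\|X_h\ze-\ze X_e\|^2=\frac1n\sum_{u,i}\int_H
\bigl\|(\la_h\xi_i)(g)\,\ga_g(u)\ze-\xi_i(g)\,\ze\ga_g(u)\bigr\|^2\,dg.
\]
The vector in the integrand equals
$(\la_h\xi_i-\xi_i)(g)\ga_g(u)\ze+\xi_i(g)[\ga_g(u),\ze]$. So
(\ref{eq:kappa}) yields
\[
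\|X_h\ze-\ze X_e\|\leq(\Delta_0(h)+\Delta_1(h))\|\ze\|+\de/\sqrt2.
\]
The same bound holds for $\|X_h^*\ze-\ze X_e^*\|$, with $u^*$ in place of
$u$ and $\overline{\xi_i}$ in place of $\xi_i$. Parseval's identity also
shows that the individual terms have finite norms. We apply
Lemma \ref{lem:Lip} on $\cL:=\cL_0\oplus L^2(H)$ to $f(s)=|s|$ and
\[
a=\begin{pmatrix}0&X_h^*\\X_h&0\end{pmatrix},\qquad
b=\begin{pmatrix}0&X_e^*\\X_e&0\end{pmatrix}.
\]
The upper left corners of $|a|$ and $|b|$ are $|X_h|$ and $|X_e|$, and
(\ref{eq:upper}) follows.

\smallskip\noindent{\bf Step 4.} \emph{The lower estimate.}

Let $X_h=v_h|X_h|$ be the polar decomposition. The contraction
$w:=v_hv_e^*\in\cP$ satisfies $wX_e-X_h=v_h(|X_e|-|X_h|)$. Evaluating this
at the vectors $\ze_0\oti\epsilon_{u,i}$, we obtain
\[
\|wJ\xi_i-J\la_h\xi_i\|\leq D\quad\mbox{for }i=0,1.
\]
The case $i=0$ gives $\|(w-1)J\xi_0\|\leq D+\Delta_0(h)$. Then
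$\|(w-1)J\xi_1\|\leq D+\Delta_0(h)+2\de$ by (\ref{eq:J}). Together with
the case $i=1$, this implies
\[
\Delta_1(h)=\|J\la_h\xi_1-J\xi_1\|\leq2D+\Delta_0(h)+2\de,
\]
which is (\ref{eq:lower}).
\end{proof}

\subsection{Construction of central sequences}

\begin{prop}\label{prop:sequence}
Let $G$ be amenable, $S$ either $\{0\}$ or $\R$, and $\ga$ a strictly
outer action of $H:=G\times S$ on an algebra $\cQ$ of the form
$(\ref{eq:Q})$. Let $g_0\in G\setminus\{e\}$, and let $\ze_0\in L^2(\cQ)$
be a unit vector. Then there is a bounded sequence of self-adjoint
$b^\nu\in\cQ$ such that
\begin{enumerate}
\item $\sup_\nu\|\ga_h(b^\nu)-b^\nu\|\to0$ as $h\to e$;
\item $\|\ga_s(b^\nu)\ze-\ze b^\nu\|\to0$ for all $s\in S$ and
$\ze\in L^2(\cQ)$;
\item $\liminf_\nu\|(\ga_{g_0}(b^\nu)-b^\nu)\ze_0\|>0$.
\end{enumerate}
\end{prop}
\begin{proof}
Take a compact model $(X,\mu)$ of the Gaussian system of the regular
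representation of $G$, and let $H$ act on it through $G$. There is
$F\in C(X,\T)$ with $c:=\|F\circ g_0^{-1}-F\|_{L^2(\mu)}>0$. The function
$m(h):=\|F\circ h^{-1}-F\|_\infty$ is continuous and vanishes on $S$.

By amenability, there are unit vectors $\xi_0^\nu\in L^2(H)$ with
$\Delta_0^\nu(h)\to0$ for all $h$. By Fubini's theorem and the invariance
of $\mu$, we can choose $o_\nu\in X$ with
\[
\int_H|F(g_0^{-1}ho_\nu)-F(ho_\nu)|^2|\xi_0^\nu(h)|^2\,dh\geq c^2.
\]
Put $\xi_1^\nu(h):=F(ho_\nu)\xi_0^\nu(h)$. Then
$\Delta_1^\nu\leq m+\Delta_0^\nu$ and
$\Delta_1^\nu(g_0)\geq c-\Delta_0^\nu(g_0)$. We apply
Lemma \ref{lem:Gram} with $\de=1/\nu$ and with $\Phi$ the first $\nu$
terms of a dense sequence, and obtain elements $y_j^\nu$. Let
$x^\nu:=\sum_j\epsilon_jy_j^\nu$, where the $\epsilon_j$ are independent
uniform random signs. Write $\langle\!\langle\eta\rangle\!\rangle
:=(\E\|\eta\|^2)^{1/2}$ for a random vector $\eta$. Since the signs are
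orthonormal and $\sum_j(y_j^\nu)^2=2$, we have for all $h$ and $\ze$,
\begin{align}
\limsup_\nu\,\langle\!\langle\ga_h(x^\nu)\ze-\ze x^\nu\rangle\!\rangle
&\leq\sqrt2\,m(h)\|\ze\|,\label{eq:x1}\\
\liminf_\nu\,\langle\!\langle(\ga_{g_0}(x^\nu)-x^\nu)\ze_0\rangle\!\rangle
&\geq c/2.\label{eq:x2}
\end{align}
Using (\ref{eq:x1}) for $h$ and for $e$, we see that it also holds with
$x^\nu\ze$ in place of $\ze x^\nu$. Dropping the index $\nu$, we have the
operator inequality
\[
\E\,x^4=\sum_{i,j}\bigl(y_i^2y_j^2+y_iy_j^2y_i+y_iy_jy_iy_j\bigr)
-2\sum_iy_i^4\leq12,
\]
where we have used $z^2+z^{*2}\leq zz^*+z^*z$ for $z=y_iy_j$.

Choose $C>0$ and a probability density $p\in C_c(H)$ such that
\[
4/C+\sqrt2\max_{\supp p}m\leq c/8.
\]
Let $f(s):=\max(-C,\min(s,C))$, and put
\[
a^\nu:=f(x^\nu),\qquad b^\nu:=\int_Hp(h)\ga_h(a^\nu)\,dh.
\]
Then $\|b^\nu\|\leq C$ and
$\|\ga_h(b^\nu)-b^\nu\|\leq C\|\la_hp-p\|_1$, so (1) holds for any choice
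of the signs.

For $s\in S$, Lemma \ref{lem:Lip} and (\ref{eq:x1}) give
$\langle\!\langle\ga_s(a^\nu)\ze-\ze a^\nu\rangle\!\rangle\to0$ for every
$\ze$. Since $s$ is central in $H$, dominated convergence shows that
\begin{equation}\label{eq:b1}
\langle\!\langle\ga_s(b^\nu)\ze-\ze b^\nu\rangle\!\rangle
\leq\int_Hp(h)\langle\!\langle\ga_s(a^\nu)\ga_h^{-1}(\ze)
-\ga_h^{-1}(\ze)a^\nu\rangle\!\rangle\,dh\to0.
\end{equation}
Next, $(f(s)-s)^2\leq s^4/C^2$ implies $\E(a^\nu-x^\nu)^2\leq16/C^2$. For
$g\in\{e,g_0\}$, we write
\[
\ga_g(b^\nu-x^\nu)=\int_Hp(h)\bigl(\ga_{gh}(a^\nu-x^\nu)
+\ga_g(\ga_h(x^\nu)-x^\nu)\bigr)\,dh.
\]
By (\ref{eq:x1}), Fatou's lemma and the choice of $C$ and $p$, we get
$\limsup_\nu\langle\!\langle\ga_g(b^\nu-x^\nu)\ze_0\rangle\!\rangle
\leq c/8$. Hence by (\ref{eq:x2}),
\begin{equation}\label{eq:b2}
\liminf_\nu\,\langle\!\langle(\ga_{g_0}(b^\nu)-b^\nu)\ze_0\rangle\!\rangle
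\geq c/4.
\end{equation}

It remains to choose the signs. The random vector in (\ref{eq:b2}) has
norm at most $2C$. So for large $\nu$, its norm exceeds $c/8$ with
probability bounded away from $0$. Let $(s_k,\ze_k)_k$ be dense in the
product of $S$ and the unit ball of $L^2(\cQ)$. By (\ref{eq:b1}), the
expectation of
$\sum_k2^{-k}\|\ga_{s_k}(b^\nu)\ze_k-\ze_kb^\nu\|^2$ tends to $0$. By
Markov's inequality, we can choose the signs so that this sum tends to $0$
and (3) holds. Then (2) follows from (1) by density.
\end{proof}

\subsection{Proof of the main theorem}

\begin{thm}\label{thm:inj}
Let $\al$ be an action of an amenable group $G$ on an injective factor
$\cM$. The following are equivalent:
\begin{enumerate}
\item $\al$ has the Rohlin property;
\item $\bal$ is strictly outer.
\end{enumerate}
If $\cM$ is semifinite, they are equivalent to the strict outerness of
$\al$. If $G$ is abelian, they are equivalent to that of $\tal$.
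\end{thm}
\begin{proof}
By Theorem \ref{thm:faithful} and Proposition \ref{prop:necessary}, (1)
implies that $\al$ and $\bal$ are strictly outer. Then so is $\tal$ by
Lemma \ref{lem:D}. For the converse implications, it suffices by
Theorem \ref{thm:faithful} to show that each $g_0\neq e$ acts
non-trivially on $\Meq$. If $\cM$ is semifinite and $\al$ is strictly
outer, this is Proposition \ref{prop:sequence} with $\cQ=\cM$ and
$S=\{0\}$.

Assume (2), and let $(b^\nu)$ be given by Proposition \ref{prop:sequence}
for $\cQ=\tcM$, $S=\R$ and $\ga=\bal$. In the equivariant copy of
$L^\infty(\R)$, take a projection $q$ such that $q_s:=\theta_s(q)$
satisfies $\int_\R q_s\,ds=1$. Put
\[
c^\nu:=\int_\R q_s\theta_s(b^\nu)q_s\,ds\in\tcM^\theta=\cM.
\]
These elements are self-adjoint and uniformly bounded. For
$\ze\in L^2(\tcM)$, the Cauchy--Schwarz inequality gives
\[
\|c^\nu\ze-\ze b^\nu\|^2
\leq\int_\R\|\theta_s(b^\nu)q_s\ze-(q_s\ze)b^\nu\|^2\,ds.
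\]
The integrand tends to $0$ pointwise, and it is dominated by a multiple of
the integrable function $\|q_s\ze\|^2$. Since $(b^\nu)$ is central, it
follows that $c^\nu-b^\nu\to0$ strongly$*$. Thus $(c^\nu)$ is central in
$\tcM$, and hence in $\cM$. Moreover, $\tal_g(c^\nu-b^\nu)\to0$
strongly$*$, uniformly for $g$ in compact sets. So $(c^\nu)$ is
equicontinuous, and it defines an element of $\Meq$ which is not fixed by
$\al_{g_0}$.

Finally, suppose that $G$ is abelian and $\tal$ is strictly outer.
Proposition \ref{prop:CT} for $\chi(g,s)=e^{-s}$ shows that $\cD(\bal)$
commutes with $L^\infty(\R)$. Hence (2) holds by Lemma \ref{lem:D}.
\end{proof}

\section{Applications}

\subsection{Classification of strictly outer actions}
Theorems \ref{thm:class} and \ref{thm:inj} and the equality
$\oInt(\cM)=\ker(\mo)$ give the following.

\begin{cor}\label{cor:module}
Let $\al,\be$ be actions of an amenable group $G$ on an injective factor,
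both satisfying the conditions of Theorem \ref{thm:inj}. Then they are
strongly cocycle conjugate if and only if $\mo(\al_g)=\mo(\be_g)$ for all
$g\in G$.
\end{cor}

In the next result, the existence of a strictly outer action is due to
Vaes \cite{Va}, and the non-amenable case goes as in Jones' proof for
discrete groups \cite{Jo}.

\begin{cor}\label{cor:unique}
Every group $G$ has a strictly outer action on $\cR$. It is unique up to
cocycle conjugacy if and only if $G$ is amenable.
\end{cor}
\begin{proof}
Let $\si$ be the infinite tensor power of the Bogoliubov action of $G$ on
the Clifford factor of $L^2(G,\R)\oti\ell^2(\N,\R)$. Both $\si$ and
$\si\oti\id_\cR$ are faithful on the equicontinuous central sequences, as
one sees by shifting an element along the tensor factors. So they are
strictly outer by Proposition \ref{prop:necessary}.

If $G$ is amenable, uniqueness follows from Theorems \ref{thm:class} and
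\ref{thm:inj}, because $\Aut(\cR)=\oInt(\cR)$. Suppose that $G$ is not
amenable. The representation $\si$ on $L^2(\cR)\ominus\C$ is contained in
a multiple of the regular one, so it has no almost invariant vectors.
Hence $\si$ is ergodic on $\cR_{\om,\si}$. The corresponding statement
fails for $\si\oti\id_\cR$, so the two actions are not cocycle conjugate.
\end{proof}

\subsection{Bicentralizers of actions}
For an action $\al$ on $\cR$, call a bounded net $(b_i)$ \emph{almost
invariant} if $\|\al_g(b_i)-b_i\|_2\to0$ uniformly on compact sets. The
\emph{bicentralizer} ${\rm B}(\cR,\al)$ of \cite{HM} consists of those
$a\in\cR$ with $\|[a,b_i]\|_2\to0$ for all such nets. By
\cite[Theorem F]{HM}, the Rohlin property in the sense of that paper is
equivalent to condition (2) below. Thus the next result and
Corollary \ref{cor:unique} establish all the assertions of
\cite[Conjecture H]{HM} in the separable setting.

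\begin{cor}
For an action $\al$ of an amenable group $G$ on $\cR$, the following are
equivalent:
\begin{enumerate}
\item $\al$ has the Rohlin property;
\item $\al$ is faithful and ${\rm B}(\cR,\al)=\C$;
\item $\al$ is strictly outer.
\end{enumerate}
\end{cor}
\begin{proof}
(3)$\Rightarrow$(1) is contained in Theorem \ref{thm:inj}.

(1)$\Rightarrow$(2). Faithfulness is clear. For any tower,
$\cR\vee\cA\cong\cR\oti L^\infty(X,\mu)$, where $\mu=\tau_\om|_\cA$. For
$u\in\cR^{\rm U}$, define a unitary in this algebra by
$w_u(x):=\al_{t(x)}(u)$. Then
$\|\al_g(w_u)-w_u\|_2\leq2\tau_\om(d_g)^{1/2}$, and for $a\in\cR$,
\[
\|[w_u,a]\|_2^2=\int_X\|[u,\al_{t(x)}^{-1}(a)]\|_2^2\,d\mu(x).
\]
The average of this quantity over the unitary group of
$M_2(\C)^{\oti k}\subset\cR$ tends to $2\|a-\tau(a)\|_2^2$ as
$k\to\infty$. So $\|[w_u,a]\|_2\geq\|a-\tau(a)\|_2$ for some $u$. Taking
better and better towers and suitable representing terms, we see that
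$a\in{\rm B}(\cR,\al)$ forces $a\in\C$.

(2)$\Rightarrow$(3). Let $x\in\cD(\al)$. If $(b_i)$ is almost invariant,
then $\pi_\al(b_i)-b_i\oti1\to0$ strongly$*$, so $[x,b_i\oti1]\to0$
strongly. Hence all slices of $x$ lie in ${\rm B}(\cR,\al)=\C$, and
$x=1\oti T$. The operator $T$ commutes with the functions
$h\mapsto\tau(c\,\al_h(b))$, $b,c\in\cR$. They generate $L^\infty(G)$ by
faithfulness, and Lemma \ref{lem:D} applies.
\end{proof}

\subsection{The injective factor of type III$_1$}
It was asked in \cite[Problem 8.8]{MT} whether the Rohlin property of a
trace scaling flow on $\cR\oti B(\ell^2)$ can be proved without knowing
that the modular automorphisms of an injective type III$_1$ factor are
approximately inner. Our arguments do so. Such a flow is strictly outer by
Proposition \ref{prop:CT}, and the semifinite case of
Theorem \ref{thm:inj} makes no use of type III factors.

Trace preserving automorphisms of $\cR\oti B(\ell^2)$ are approximately
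inner \cite{Co-outer,Co-inj}. So by Theorem \ref{thm:class}, all flows on
it with $\tau\circ\theta_s=e^{-s}\tau$ are cocycle conjugate. By Takesaki
duality, we recover the uniqueness of the injective type III$_1$ factor
due to Connes and Haagerup \cite{Co-III1,Ha}. The recent proofs in
\cite{HM,Zh} go through the bicentralizer and \cite{Co-III1}, which are
not needed here.

\section{Concluding remarks and Problems}

Condition (\ref{eq:outer}) is necessary and sufficient for the Rohlin
property, but we have reduced it to the strict outerness of $\tal$ only
for abelian groups. The obstacle lies in Proposition \ref{prop:CT}, whose
proof uses the commutativity of the group.

\begin{prob}
Let $\al$ be an action of a non-abelian amenable group on an injective
factor. Does the strict outerness of $\tal$ imply that of $\bal$?
\end{prob}

Injectivity is used in Step 1 of the proof of Lemma \ref{lem:Gram}. We
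therefore leave open the expectation of \cite{HM} that a strictly outer
action of an amenable group on an arbitrary type II$_1$ factor has trivial
bicentralizer. Nor have we treated non-separable algebras or groups.

\end{document}
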